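# Accumulation of jumping numbers: a criterion for threefolds, and examples in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when, and at which exponents, the de Fernex–Hacon jumping numbers of a normal threefold accumulate. The answer is governed by a class in the first cohomology of a finite graph. We give an explicit threefold on which accumulation occurs, and three is the smallest possible dimension. The same equations show that $F$-jumping numbers can accumulate in every positive characteristic. We also construct fourfolds with accumulation whose singularities are rational and log canonical, respectively $F$-rational and $F$-pure.

## 1. Introduction

Let $X$ be a normal variety over an algebraically closed field $k$, and let $\mathfrak a$ be a nonzero ideal sheaf. We study the jumping numbers of the multiplier ideals $\mathcal J(X,\mathfrak a^t)$ of de Fernex and Hacon [dFH] in characteristic $0$. In characteristic $p$ we study those of the big test ideals $\tau(X,\mathfrak a^t)$, called $F$-jumping numbers.

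### Known results

Urbinati [U, Theorem 5.2] proved that jumping numbers do not accumulate if $X$ is projective with log terminal or isolated singularities. Graf [G] proved discreteness when $K_X$ is $\mathbb Q$-Cartier outside a finite set, which includes threefolds with rational singularities. Graf and Schwede [GS] proved it, in all characteristics, when the anticanonical algebra is finitely generated outside a finite set.

In the other direction, Hacon and Urbinati [HU, Theorem 1.2] recently constructed a complex **fourfold** whose jumping numbers accumulate. It is locally a double cover of a product of two cones over an elliptic curve, so its singularities are not rational.

In characteristic $p>2$, Ajit [A] showed that $F$-jumping numbers can be irrational. To my knowledge, their discreteness on normal varieties (see [BSTZ, §6] and [GS]) has remained open. So has discreteness in characteristic $0$ for threefolds, and for rational or log canonical singularities.

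### New results

Let $X$ be a normal threefold, $o\in X$ a closed point, and $C$ an irreducible curve through $o$. In §4 we define a finite graph $\Gamma_C$ and a class
$$\rho_C(K_X)\in H^1(\Gamma_C,\mathbb Q),$$
computed by linear algebra from intersection numbers on one resolution. We call $C$ *obstructed at $o$* if this class is nonzero. Informally, $K_X$ defines a line bundle on the cycles of exceptional curves over the general point of $C$. The class $\rho_C$ records the order of vanishing at $o$ of its gluing constants.

Recall the two relative canonical divisors $K_{Y/X}=K_Y+f^*(-K_X)$ and $K^-_{Y/X}=K_Y-f^*K_X$ of [dFH].

**Theorem A.** *Let $X$ be a normal threefold in characteristic $0$, and $o\in X$ a closed point. The following are equivalent.*

1. *For every $\mathfrak a\ne0$, the jumping numbers at $o$ have no accumulation point.*
2. *There is a constant $c$ such that $\operatorname{ord}_E(K_{Y/X}-K^-_{Y/X})\le c\operatorname{ord}_E(\mathfrak m_o)$ for every prime divisor $E$ with centre $o$, on every model $Y$.*
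3. *No curve is obstructed at $o$.*

*Moreover, if $\dim V(\mathfrak a)\le1$, the accumulation points at $o$ are exactly the jumping numbers at the generic points of the curves obstructed at $o$.*

Theorem 5.2 describes the accumulation points for an arbitrary ideal.

A curve is unobstructed if $K_X$ is $\mathbb Q$-Cartier at its generic point. This recovers, for threefolds in characteristic $0$, the discreteness results quoted above. A curve is also unobstructed if the resolution graph of the transversal surface singularity is a tree, with curves of arbitrary genus (Corollary 5.3).

**Theorem B.** *Let $X$ be a normal threefold in characteristic $p>0$. If an irreducible component of $V(\mathfrak a)$ is a curve obstructed at $o$, then the $F$-jumping numbers at $o$ have infinitely many accumulation points.*

**Theorem C.** *Let $X\subset\mathbb A^5$, with coordinates $x,y,w,z,\lambda$, be defined by*
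$$\operatorname{rank}\begin{pmatrix} w&(x-y)(x-\lambda y)&z\\ x-y&z&-xy-w^3\end{pmatrix}\le1,$$
*and let $\mathfrak a=(x,y,w)$. In every characteristic, $X$ is a normal Cohen–Macaulay threefold.*

*In characteristic $0$, the accumulation points of the jumping numbers at the origin are exactly $\frac12,\frac32,\frac52,\dots$. In every characteristic $p>0$, all but finitely many of these numbers are accumulation points of $F$-jumping numbers.*

**Theorem D.** *In every characteristic there are a normal fourfold $X$, smooth outside a curve, and an ideal whose jumping numbers (respectively $F$-jumping numbers) accumulate, such that:*

- *in characteristic $0$, $X$ has rational singularities and $(X,\Delta)$ is log canonical for some boundary $\Delta$;*
- *in characteristic $p$, $X$ is $F$-rational and $F$-pure.*

The dimension in Theorem C is minimal in every characteristic, by [GS]. The dimension in Theorem D is minimal in characteristic $0$, by [G]. We do not prove a converse to Theorem B.

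The key step is Lemma 3.1, which shows that a certain asymptotic order of vanishing has infinite slope. Related unboundedness phenomena appear in [L] and [HU]. The use of intersection numbers to propagate bounds along a dual complex is in the spirit of [BFJ]. Cones are used as in [U]. The idea of controlling test ideals at large exponents by vanishing theorems appears in [ST] and [A].

## 2. Conventions

A *valuation* is a positive rational multiple of $\operatorname{ord}_E$, where $E$ is a prime divisor over $X$. We fix a rational top form $\theta$, which determines compatible canonical divisors on all models. For a prime divisor $E$ on a normal model $Y'$, put
$$a_m(\operatorname{ord}_E)=1+\operatorname{ord}_EK_{Y'}-\tfrac1m\operatorname{ord}_E\mathcal O_X(-mK_X),\qquad a_X=\sup_m a_m,$$
and extend homogeneously. We have $a_m\le a_{mm'}$. If $v$ has a centre on a smooth model $Y$, with usual log discrepancy $a_Y(v)$, then
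$$a_m(v)=a_Y(v)+v(K_Y)-\tfrac1m v(\mathcal O_X(-mK_X)).\tag{2.1}$$

**Characteristic $0$.** The definition in [dFH, §4] amounts to the following. A germ $g$ at a point lies in $\mathcal J(X,\mathfrak a^t)$ if and only if, for some $m$, we have $v(g)+a_m(v)>t\,v(\mathfrak a)$ for all $v$ whose centre contains that point.

**Characteristic $p$.** Write $q=p^e$. Define $\Phi^e$ on $k(X)$ by $\operatorname{Tr}^e(h\theta)=\Phi^e(h)\theta$, where $\operatorname{Tr}$ is the trace of Frobenius. For affine $X$, the maps $F^e_*\mathcal O_X\to\mathcal O_X$ are the maps $h\mapsto\Phi^e(sh)$ with $s\in\mathcal O_X((1-q)K_X)$. The ideal $\tau=\tau(X,\mathfrak a^t)$ is the smallest nonzero ideal with
$$\Phi^e\big(\mathfrak a^{\lceil t(q-1)\rceil}\cdot\tau\cdot\mathcal O_X((1-q)K_X)\big)\subseteq\tau\quad\text{for all }e.\tag{2.2}$$
It commutes with localization and is trivial on $X_{\rm reg}\setminus V(\mathfrak a)$. See [S] and [BSTZ].

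Write $I(t)$ for $\mathcal J(X,\mathfrak a^t)$ or $\tau(X,\mathfrak a^t)$, according to the characteristic. This family is decreasing and right continuous. Hence $t_0$ is an accumulation point of the jumping numbers at $o$ if and only if $I(t)_o$ is nonconstant on every interval $(t_0-\varepsilon,t_0)$.

**Lemma 2.1.** *If $g\in I(t)_o$ and the centre of $v$ contains $o$, then $v(g)+a_X(v)>t\,v(\mathfrak a)$.*

*Proof.* In characteristic $0$ this is immediate. In characteristic $p$, take $X$ affine and $v=\operatorname{ord}_E$, and put $b=1+\operatorname{ord}_EK_{Y'}$. The trace sends a form of order $n$ along $E$ to a form of order at least $\lfloor n/q\rfloor$. Thus
$$v(\Phi^e h)+b\ge (v(h)+b)/q.$$
Also $v(\mathcal O_X((1-q)K_X))\ge(q-1)(b-a_X(v))$. These two inequalities show that the nonzero ideal $\{g:v(g)+a_X(v)>t\,v(\mathfrak a)\}$ satisfies (2.2). It therefore contains $\tau$. ∎

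For a $\mathbb Q$-divisor $L$ on a smooth variety, put
$$v(|mL|)=\min_{N\in|mL|}v(N),\qquad \sigma_v(L)=\inf_m \tfrac1m v(|mL|)\in[0,\infty],$$
where $m$ runs over the positive integers with $mL$ integral.

## 3. The obstruction class

In this section the characteristic is arbitrary. Fix the following data.

- $Y$ is a smooth threefold, $S=\sum S_i$ is a reduced divisor, and $M=\sum\mu_lF_l$ is an effective divisor with support $F$. The divisor $S+F$ is reduced with simple normal crossings.
- Each $S_i$ has a projective morphism $\pi_i:S_i\to C_i$ with connected fibres onto a smooth curve. The divisor $M|_{S_i}$ is the pullback of a nonzero effective divisor on $C_i$.
- $L$ is a $\mathbb Q$-divisor on $Y$ of degree zero on the fibres of every $\pi_i$.

A *vertical curve* is an irreducible component $Z$ of $S\cap F$. It is smooth and projective, and lies on exactly one $S_i$ and one $F_l$.

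Define a graph $\Gamma$ as follows. Its vertices are the connected components of the sets $S_i\cap F$, so each vertex is the support of a fibre of some $\pi_i$. Its edges are the points of $S_i\cap S_j\cap F$, for $i\ne j$.

Let $\nu\subset S_i$ be a vertex. By Zariski's lemma on the intersection form of a fibre, there is a $\mathbb Q$-divisor $\Psi_\nu=\sum_{Z\subset\nu}\psi_ZZ$ on $S_i$ with
$$(L|_{S_i}-\Psi_\nu)\cdot Z=0\quad\text{for all }Z\subset\nu.\tag{3.1}$$
It is unique up to adding a multiple of the part of $M|_{S_i}$ supported on $\nu$.

An oriented edge is a point where a vertical curve $Z\subset S_i\cap F_l$ meets a vertical curve $Z'\subset S_j\cap F_l$. Assign to it the number $(\psi_{Z'}-\psi_Z)/\mu_l$. This cochain is well defined up to a coboundary, so it gives a class
$$\rho(L)\in H^1(\Gamma,\mathbb Q).$$
The class is linear in $L$, depends only on the numbers $L\cdot Z$, and vanishes if $L$ is supported on $F$.

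The class vanishes on a connected component of $\Gamma$ exactly when, on that component, (3.1) has a solution with
$$\psi_Z=\psi_{Z'}\quad\text{at every edge}.\tag{3.2}$$
These equations have rational coefficients, so a real solution suffices.

For a vertical curve $Z\subset S_i\cap F_l$ and rational $s>0$, let $v_{Z,s}$ be the monomial valuation at the generic point of $Z$ with weight $1$ on $S_i$ and weight $s$ on $F_l$. For any fixed nonzero function, divisor or ideal,
$$v_{Z,s}(\cdot)=\operatorname{ord}_{S_i}(\cdot)+O(s)\qquad(s\to0).\tag{3.3}$$

**Lemma 3.1.** *If $\rho(L)$ is nonzero on the connected component of $\Gamma$ to which $Z$ belongs, then*
$$\lim_{s\to0}\ \sigma_{v_{Z,s}}(L)/s=\infty .$$

*Proof.* **Step 1: exponents.** Let $Z\subset S_i\cap F_l$ be any vertical curve. At a closed point of $Z$ choose coordinates $y,u,z$ with $S_i=\{y=0\}$ and $F_l=\{u=0\}$. For an effective divisor $N$ with local equation $g$, set
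$$\Sigma_Z(N)=\{(a,b)\in\mathbb Z_{\ge0}^2: g\notin(y^{a+1},u^{b+1})\}.$$
The ideal $(y^{a+1},u^{b+1})$ has no embedded components. So the condition can be tested at the generic point of $Z$, or in the completion at any closed point of $Z$. We have
$$v_{Z,s}(N)=\min\{a+sb:(a,b)\in\Sigma_Z(N)\}.$$

If $(a,b)$ is minimal in $\Sigma_Z(N)$ for the product order, then $g\equiv g_{ab}(z)y^au^b$ modulo $(y^{a+1},u^{b+1})$. The coefficients $g_{ab}$ glue to a nonzero section of $\mathcal O(N-aS_i-bF_l)|_Z$.

Let $\Lambda_Z\subset\mathbb R^2$ be the closure of the union of the sets $\frac1m\Sigma_Z(N)$, over all $m$ and all $N\in|mL|$. Put
$$\psi_Z=\inf\{\beta:(0,\beta)\in\Lambda_Z\}\in[0,\infty].$$
Suppose the conclusion of the lemma fails for $Z$. Then there are $s_n\to0$ and $(\alpha_n,\beta_n)\in\Lambda_Z$ with $\alpha_n+s_n\beta_n=O(s_n)$, so $\psi_Z<\infty$. We show that the numbers $\psi$ are then finite on the whole connected component and satisfy (3.1) and (3.2). This contradicts the hypothesis.

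**Step 2: a degree inequality.** Suppose $\psi_Z<\infty$. Choose $N_n\in|m_nL|$ and $(a_n,b_n)\in\Sigma_Z(N_n)$ with $(a_n,b_n)/m_n\to(0,\psi_Z)$. Replace each $(a_n,b_n)$ by a minimal element below it. By the definition of $\psi_Z$, the limit is unchanged.

Let $x$ run over the points of $Z$ lying on a third component of $S+F$, and take $z$ to be an equation of that component. Let $c_{n,x}$ be the order at $x$ of the section from Step 1. Then the monomial $y^{a_n}u^{b_n}z^{c_{n,x}}$ occurs in the equation of $N_n$ at $x$, and
$$\sum_xc_{n,x}\le(m_nL-a_nS_i-b_nF_l)\cdot Z .$$
After passing to a subsequence, $c_{n,x}/m_n\to c_x\ge0$, and
$$\sum_xc_x\le L\cdot Z-\psi_Z\,(Z^2)_{S_i}.\tag{3.4}$$

**Step 3: within a vertex.** Suppose the third component at $x$ is $F_{l'}$, and let $Z'\subset S_i\cap F_{l'}$ pass through $x$. Then $(a_n,c_{n,x})\in\Sigma_{Z'}(N_n)$, so $\psi_{Z'}\le c_x$.

Hence $\psi$ is finite on all components of the vertex $\nu$ containing $Z$, and Step 2 applies to each of them. With $\Psi_\nu=\sum_{Z\subset\nu}\psi_ZZ$, inequality (3.4) gives
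$$(L|_{S_i}-\Psi_\nu)\cdot Z\ \ge\sum_{x\in Z\text{ an edge}}c_x\ \ge0\qquad(Z\subset\nu).$$
The left sides, weighted by the multiplicities of the fibre, sum to zero. So (3.1) holds, and $c_x=0$ at every edge.

**Step 4: across an edge.** Suppose the third component at $x$ is $S_j$, and let $Z'\subset S_j\cap F_l$ pass through $x$. Then $(c_{n,x},b_n)\in\Sigma_{Z'}(N_n)$. Since $c_x=0$, we get $(0,\psi_Z)\in\Lambda_{Z'}$, so $\psi_{Z'}\le\psi_Z$. Finiteness therefore propagates over the connected component. Exchanging $Z$ and $Z'$ gives (3.2). ∎

## 4. Normal threefolds

Let $X$ be a normal threefold in any characteristic, $o$ a closed point, and $\mathfrak a\ne0$. Choose a projective resolution $f:Y\to X$ such that:

- $\mathfrak a\mathcal O_Y=\mathcal O_Y(-A)$ and $\mathfrak m_o\mathcal O_Y=\mathcal O_Y(-M)$;
- $\operatorname{Exc}(f)\cup\operatorname{Supp}A$ is a simple normal crossing divisor;
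- the negative of some effective exceptional divisor is $f$-ample.

Such resolutions exist by Hironaka's theorem in characteristic $0$, and by [CP] together with [KW] in characteristic $p$.

Let $F=\operatorname{Supp}M$. Let the $S_i$ be the exceptional prime divisors mapping onto curves through $o$, and let $\pi_i:S_i\to C_i$ be the Stein factorizations. Shrink $X$ to an affine neighbourhood of $o$ so that:

- $\operatorname{Exc}(f)=S\cup F$;
- the fibres of $\pi_i$ not lying over $o$ are irreducible;
- no component of any $S_i\cap S_j$ maps to a point.

The last condition can be achieved because, by normal crossings, no such component maps to $o$. It implies that divisors $S_i$ over different curves are disjoint.

For a Weil divisor $D$ on $X$, let $L_D$ be its strict transform plus the unique rational combination of the $S_i$ making the degree zero on the fibres of all $\pi_i$. This is Mumford's pullback over the generic points of the curves $f(S_i)$.

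We are now in the setting of §3. The graph $\Gamma$ is a disjoint union of graphs $\Gamma_C$, one for each irreducible curve $C\ni o$. Here $\Gamma_C$ is empty if no $S_i$ maps onto $C$.

**Definition.** Put $\rho_C(D)=\rho(L_D)|_{\Gamma_C}$. The curve $C$ is *obstructed at $o$* if $\rho_C(K_X)\neq0$.

The class $\rho_C(D)$ is linear in $D$ and vanishes on principal divisors. Corollary 4.3 shows that being obstructed does not depend on the resolution.

Put $L=L_{-K_X}+nM$ with $n\gg0$. We claim that $H^0(Y,mL)=H^0(X,-mK_X)$ whenever $mL$ is integral. Let $0\ne g\in H^0(X,-mK_X)$. The divisor $\operatorname{div}g+mL$ is effective along the $S_i$, by negative definiteness over the generic points of the curves. It is effective along $F$ for $n\gg0$, independently of $m$ and $g$, because $gg_0^m$ is regular for a fixed $0\ne g_0\in H^0(X,K_X)$. This proves the claim.

By (2.1) we obtain
$$\begin{aligned}a_m(v)&=a_Y(v)+v(K_Y+L)-\tfrac1mv(|mL|),\\ a_X(v)&=a_Y(v)+v(K_Y+L)-\sigma_v(L).\end{aligned}\tag{4.1}$$
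Set $\alpha_i=1+\operatorname{ord}_{S_i}(K_Y+L)$.

**Proposition 4.1.** *Let $C$ be obstructed at $o$, with generic point $\eta$. Let $S_i$ map onto $C$, and let $t_0>0$. Suppose that for every $t<t_0$ there is $g\in I(t)_\eta$ with*
$$\operatorname{ord}_{S_i}g+\alpha_i=t_0\operatorname{ord}_{S_i}\mathfrak a.\tag{4.2}$$
*Then $t_0$ is an accumulation point of the jumping numbers at $o$.*

*Proof.* Every connected component of $\Gamma_C$ has a vertex on $S_i$. Indeed, $f^{-1}(\eta)$ is connected, and each curve in $S_j\cap S_{j'}$ surjects onto $C_j$, so it meets every fibre of $\pi_j$. We may therefore choose a vertical curve $Z\subset S_i$ to which Lemma 3.1 applies. The valuations $v_s=v_{Z,s}$ have centre $o$.

Suppose $I(t)_o$ is constant on some interval $(t_0-\varepsilon,t_0)$. Clearing a denominator that is a unit at $\eta$, we obtain a single $g$ that satisfies (4.2) and lies in $I(t)_o$ for all $t<t_0$. By Lemma 2.1, (4.1), (3.3), and the equality $a_Y(v_s)=1+s$,
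$$0\le v_s(g)+a_X(v_s)-t_0v_s(\mathfrak a)=O(s)-\sigma_{v_s}(L).$$
This contradicts Lemma 3.1. ∎

We now prove a complementary upper bound. Fix an effective exceptional divisor $G$ with $L-G$ ample. Its support contains every $S_i$. Write $S=S^{\rm un}+S^{\rm ob}$, according as $f(S_i)$ is unobstructed or obstructed. Write $G=G^{\rm un}+G^{\rm ob}+G^F$ correspondingly, with $G^F$ supported on $F$.

**Proposition 4.2.** *For each rational $\varepsilon\in(0,1]$ there are an integer $c>0$ and $0\ne h\in\mathcal O(X)$ with the following property. For every $\delta>0$ and all sufficiently divisible $m$,*
$$\tfrac1mv(|mL|)\le\varepsilon\, v(G^{\rm ob})+c\,v(M)+\delta\, v(h)\quad\text{for all valuations }v\text{ with a centre on }X.$$

*Proof.* **Valuations with $v(S^{\rm un})=0$.** The divisor $L$ is numerically trivial over $X\setminus\{o\}$. So $L-\varepsilon G=(1-\varepsilon)L+\varepsilon(L-G)$ is relatively ample there. Since $X$ is affine, the base ideal of some multiple of $L-\varepsilon G$ is cosupported in $F$. Hence there is $c_1$ with
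$$\tfrac1mv(|mL|)\le\varepsilon v(G)+c_1v(M)$$
for all $v$ and all sufficiently divisible $m$. This gives the claim when $v(S^{\rm un})=0$.

**Valuations with $v(S^{\rm un})>0$.** Here $v(G^{\rm ob})=0$, since $S^{\rm un}$ and $S^{\rm ob}$ are disjoint. Put $L_1=L-G^{\rm ob}-G^F$. Its class $\rho$ vanishes on the part of $\Gamma$ coming from $S^{\rm un}$. Choose a rational solution $(\psi_Z)$ of (3.1) and (3.2) for $L_1$ there. After adding a multiple of $M$, all $\psi_Z$ are positive.

Choose $m_0$ clearing all denominators, and regard $T=m_0G^{\rm un}$ as a subscheme of $Y$. By (3.2), $\psi$ is constant on each connected component of $F_l\cap S^{\rm un}$. Each connected component of $F_l|_T$ is an effective Cartier divisor on $T$. Summing these with coefficients $m_0\psi$ gives an effective Cartier divisor $\Psi$ on $T$.

The divisor $m_0L_1|_T-\Psi$ has degree zero on every complete curve in $T$. For curves over $o$ this is (3.1). Any other complete curve is the support of a whole fibre of some $\pi_i$, and is disjoint from $\Psi$.

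Let $\beta:Y'\to Y$ be the blowup of the subscheme $\Psi\subset Y$, with exceptional Cartier divisor $B$. Locally $\Psi$ is defined by a regular sequence $(\gamma,u)$, where $\gamma$ defines $T$. So locally $Y'=\{\gamma U=uV\}\subset Y\times\mathbb P^1$. Thus $\beta^*T=T'+B$, where $T'=\{\gamma=V=0\}$ is an effective Cartier divisor mapping isomorphically onto $T$. Under this isomorphism $B|_{T'}=\Psi$. Consider
$$P=\beta^*(m_0L_1)-B=\beta^*\big(m_0(L-G)\big)+T'.$$
The first expression shows that $P$ has degree zero on complete curves in $T'$. The second shows that it has nonnegative degree on all other complete curves. Therefore $P$ is nef over $X$.

Since $Y'$ is projective and birational over the affine variety $X$, there is an effective Cartier divisor $G'$ with $-G'$ ample. There is also $0\ne h\in\mathcal O(X)$ with $\operatorname{div}h\ge G'$. For rational $\delta>0$ the divisor $P-\delta m_0G'$ is ample. Hence, for sufficiently divisible $m$ and all $v$,
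$$\tfrac1mv(|mL|)\le v(G^{\rm ob}+G^F)+\tfrac1{m_0}v(B)+\delta v(h).$$
Both $G^F$ and $B$ are bounded by multiples of the pullback of $M$. As $v(G^{\rm ob})=0$ in the present case, the claim follows. ∎

Let $d_X$ be the homogeneous function on valuations with $d_X(\operatorname{ord}_E)=\operatorname{ord}_E(K_{Y'/X}-K^-_{Y'/X})$. Explicitly,
$$d_X(v)=\inf_m\tfrac1m\,v\big(\mathcal O_X(mK_X)\cdot\mathcal O_X(-mK_X)\big).$$

**Corollary 4.3.**

(a) *A curve $C$ is unobstructed at $o$ if and only if there is $h\in\mathcal O_{X,o}$, not identically zero on $C$, with $d_X(v)\le v(h)$ for all $v$ with centre $o$.*

(b) *No curve is obstructed at $o$ if and only if there is $c$ with $d_X(v)\le c\,v(\mathfrak m_o)$ for all such $v$.*

*Proof.* Put $L^+=L_{K_X}+nM$, enlarging $n$ if necessary. Then
$$d_X(v)=\sigma_v(L)+\sigma_v(L^+)-2n\,v(M).$$
The proof of Proposition 4.2 applies equally to $L^+$. Letting $\delta\to0$ gives $d_X(v)\le c'\,v(S^{\rm ob}+M)$ for some $c'$. This proves both "only if" statements. In (a), take $h$ vanishing to high order at $o$ and along the obstructed curves.

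If $C$ is obstructed, Lemma 3.1 gives a vertical curve $Z$, on some $S_i$ over $C$, with $d_X(v_{Z,s})/s\to\infty$. On the other hand, (3.3) gives $v_{Z,s}(h)=O(s)$ and $v_{Z,s}(\mathfrak m_o)=O(s)$. ∎

## 5. Proof of Theorem A

In this section the characteristic is $0$. Put $N_t=K_Y+L-tA$.

**Lemma 5.1.** *With $\varepsilon$ and $c$ as in Proposition 4.2, for all $t\ge0$ we have*
$$H^0(Y,\lceil N_t-\varepsilon G^{\rm ob}-cM\rceil)\subseteq\mathcal J(X,\mathfrak a^t)\subseteq H^0(Y,\lceil N_t\rceil).$$
*The second inclusion is an equality at the generic point of every curve.*

*Proof.* The second inclusion follows from (4.1), applied to the prime divisors of $Y$.

For the first, put $N=N_t-\varepsilon G^{\rm ob}-cM$ and $\Theta=\lceil N\rceil-N$. The divisor $\Theta$ has simple normal crossing support and coefficients in $[0,1)$. So $(Y,\Theta+\delta\operatorname{div}h)$ is klt for small $\delta>0$. Let $g\in H^0(Y,\lceil N\rceil)$ and let $m$ be sufficiently divisible. Proposition 4.2 and (4.1) give, for all $v$,
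$$v(g)+a_m(v)-t\,v(\mathfrak a)\ge a_Y(v)-v(\Theta)-\delta v(h)>0.$$

For the last assertion, note that $M$ disappears over the generic point of a curve, and that $\lceil N_t-\varepsilon G^{\rm ob}\rceil=\lceil N_t\rceil$ for small $\varepsilon$. ∎

For a curve $C\ni o$ with generic point $\eta$, define $\mathcal T_C(\mathfrak a)$ to be the set of $t_0>0$ for which (4.2) holds for some $S_i$ over $C$ and some $g\in\bigcap_{t<t_0}\mathcal J(X,\mathfrak a^t)_\eta$. By Lemma 5.1, this is a discrete set of rational numbers, computed on the surface singularity $\operatorname{Spec}\mathcal O_{X,\eta}$.

**Theorem 5.2.** *For every $\mathfrak a\neq0$, the set of accumulation points of the jumping numbers at $o$ is*
$$\bigcup_{C\text{ obstructed at }o}\mathcal T_C(\mathfrak a).$$

*Proof.* Proposition 4.1 gives one inclusion.

Let $t_0>0$ lie outside the union. Choose $t_1<t_0$ so that $\lceil N_t\rceil$ is constant on $(t_1,t_0)$, and let $U$ be its module of sections. Let $0\ne g\in U$. By Lemma 5.1, $g$ lies in $\mathcal J(X,\mathfrak a^t)$ at the generic point of every curve, for all $t<t_0$. So for $S_i\subset S^{\rm ob}$ the number
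$$\operatorname{ord}_{S_i}g+\alpha_i-t_0\operatorname{ord}_{S_i}\mathfrak a$$
is nonnegative, and it is nonzero by the choice of $t_0$. It lies in a fixed coset of $\mathbb Z$. Hence it exceeds $\varepsilon\operatorname{ord}_{S_i}G$ for some $\varepsilon>0$ independent of $g$.

Thus $U\subseteq H^0(Y,\lceil N_t-\varepsilon G^{\rm ob}\rceil)$ for all $t\in(t_1,t_0)$. Lemma 5.1 gives
$$\mathfrak m_o^{\,c}\,U\subseteq\mathcal J(X,\mathfrak a^t)\subseteq U\qquad(t_1<t<t_0),$$
with $c$ independent of $t$. Since $U/\mathfrak m_o^cU$ has finite length, the ideals stabilize as $t\uparrow t_0$. ∎

*Proof of Theorem A.* Suppose $\dim V(\mathfrak a)\le1$. Then $A$ is exceptional, so by Lemma 5.1 the set $\mathcal T_C(\mathfrak a)$ consists of all jumping numbers at the generic point of $C$. Theorem 5.2 gives the last assertion. It also gives (3)⇒(1).

If $C$ is obstructed, take $\mathfrak a$ to be its ideal. The ideals $\mathcal J(X,\mathfrak a^t)_\eta$ are nonzero, and their order along any $S_i$ over $C$ tends to infinity with $t$. So $\mathcal T_C(\mathfrak a)\ne\emptyset$, which gives (1)⇒(3).

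The equivalence (2)⇔(3) is Corollary 4.3(b). ∎

**Corollary 5.3.** *Let $X$ be a normal threefold in characteristic $0$. Suppose each irreducible curve $C\subset\operatorname{Sing}X$ satisfies one of the following:*

- *$K_X$ is $\mathbb Q$-Cartier at the generic point of $C$;*
- *the fibre of a log resolution over a general point of $C$ has a tree as its dual graph.*

*Then the jumping numbers of every nonzero ideal on $X$ are discrete.*

*Proof.* In the first case, apply Corollary 4.3(a) with a suitable $h\in\mathcal O_X(mK_X)\cdot\mathcal O_X(-mK_X)$. This also covers curves not contained in $\operatorname{Sing}X$.

In the second case, the dual graph $\bar\Gamma$ of the geometric generic fibre over $C$ is a tree. This property is unchanged by point blowups, so it holds on our resolution. Let $o'$ be a point over $o$ of the normalization of $C$, and let $K'$ be the completion of $k(C)$ at $o'$. The points over $o'$ of the smooth curves $C_i$ and $S_i\cap S_j$ correspond to the $\operatorname{Gal}(\bar K'/K')$-orbits on their geometric generic fibres over $C$.

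So the part of $\Gamma_C$ over $o'$ is the quotient of $\bar\Gamma$ by a finite group. No edge is reversed, since its ends lie on different $S_i$. Hence $H^1(\Gamma_C,\mathbb Q)=0$.

Thus no curve is obstructed at any point. For each $t_0$, the proof of Theorem 5.2 gives stabilization on a neighbourhood of each closed point. Finitely many such neighbourhoods cover $X$. ∎

## 6. Proof of Theorem B

Let $C$ be the given curve and $\eta$ its generic point. Put $R=\mathcal O_{X,\eta}$ and $V=Y\times_X\operatorname{Spec}R$. Then $V$ is a regular surface, and we restrict all divisors to it. The $S_j$ over $C$ become its exceptional curves, and $L$ becomes numerically trivial.

The ideal $\mathfrak aR$ is primary to the maximal ideal. So $A$ is exceptional, $-A$ is nef, and some $E=S_i$ has $A\cdot E<0$. We prove the following more precise statement.

> Every sufficiently large $t_0$ with $\alpha_i-t_0\operatorname{ord}_E\mathfrak a\in\mathbb Z$ is an accumulation point of $F$-jumping numbers at $o$.

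We use relative vanishing for regular surfaces, valid in all characteristics [K, Theorem 10.4]. If $N$ is a nef $\mathbb Q$-divisor on $V$ with exceptional fractional part, then
$$H^1(V,K_V+\lceil N\rceil)=0.\tag{6.1}$$

**A function of the right order.** Put $P=\lfloor L-t_0A\rfloor-G_0$, where $G_0$ is an effective integral divisor supported on the exceptional curves other than $E$. The fractional part of $L-t_0A$ is bounded. So by negative definiteness we can choose $G_0$, independently of $t_0$, with $P\cdot S_j\ge0$ for all $j\ne i$. We have $P\cdot E\to\infty$ as $t_0\to\infty$. Also, $P$ and $L-t_0A$ have the same coefficient along $E$.

Let $\mathcal B$ be the kernel of the surjective trace map $F_*\omega_E\to\omega_E$. On the projective curve $E$ over $k(C)$, the twist of a fixed coherent sheaf by any line bundle of large degree has no $H^1$. So for large $t_0$:

- $P$ is nef;
- $H^0(E,\omega_E(P))\ne0$;
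- $H^1(E,\mathcal B\otimes\mathcal O(p^jP))=0$ for all $j\ge0$.

By (6.1) and the last vanishing, both maps
$$H^0(V,K_V+E+qP)\xrightarrow{\ \rm res\ }H^0(E,\omega_E(qP))\xrightarrow{\ \operatorname{Tr}^e\ }H^0(E,\omega_E(P))$$
are surjective for every $q=p^e$. The trace commutes with residues. So there is $h\in H^0(V,K_V+E+qP)$ such that $g=\Phi^e(h)\in H^0(V,K_V+E+P)$ has nonzero residue along $E$. This $g$ satisfies (4.2).

**Membership in the test ideal.** Fix $t<t_0$ and put $\tau=\tau(R,\mathfrak a^t)$. This ideal is trivial on the punctured spectrum, so $\mathfrak a^{n_0}R\subseteq\tau$ for some $n_0$. Put $n=\lceil t(q-1)\rceil+n_0$ and
$$U_j=H^0(V,K_V+\lceil qL\rceil-jA).$$
For $q\gg0$ we have $qt_0\ge n+2$. Since $E\le A$, this gives $h\in U_{n+1}$.

The closed fibre of $V$ is a curve over an infinite field, so two general elements of $\mathfrak aR$ generate $\mathcal O_V(-A)$. Their Koszul complex and (6.1) give $U_j=\mathfrak aU_{j-1}$ for $j\ge2$. Pushing divisors forward gives $U_1\subseteq\mathcal O_X((1-q)K_X)_\eta$. Hence
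$$h\in\mathfrak a^nU_1\subseteq\mathfrak a^{\lceil t(q-1)\rceil}\cdot\tau\cdot\mathcal O_X((1-q)K_X)_\eta .$$
By (2.2), $g\in\tau$. Proposition 4.1 finishes the proof. ∎

## 7. Proof of Theorem C

Put $u=x-y$, $\ell=x-\lambda y$ and $r=xy+w^3$. The equations of $X$ are
$$wz=u^2\ell,\qquad uz=-wr,\qquad z^2=-u\ell r .$$

**Normality.** Forgetting $z$ gives a finite map from $X$ to the hypersurface
$$H=\{\varphi=0\}\subset\mathbb A^4,\qquad\varphi=w^2r+u^3\ell .$$
The polynomial $\varphi$ is linear in $\lambda$ with coprime coefficients, so $H$ is integral. The map is an isomorphism away from $\{u=w=0\}$, whose preimage is the plane $D_1=\{u=w=z=0\}$. Thus $X$ has the expected codimension two, so it is Cohen–Macaulay. It follows that $X$ is integral.

We have $\partial_\lambda\varphi=-u^3y$. Apart from $\{u=w=0\}$, the divisors of $H$ inside $\{uy=0\}$ are $\{u=r=0\}$ and $\{y=w^5+x^4=0\}$. On the first, $\partial_x\varphi=w^2y$ is not identically zero. On the second, $\partial_y\varphi=xw^2-(3+\lambda)x^3$ is not identically zero.

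At the generic point of $D_1$, the functions $\ell$ and $r$ are units. So $z$ generates the maximal ideal there, with $\operatorname{ord}u=2$ and $\operatorname{ord}w=3$. Hence $X$ is regular in codimension one, and so it is normal.

**The canonical class.** We have $\mathcal O_X=\mathcal O_H+\mathcal O_Hz$, with conductor $(u,w)$. Taking $\theta$ to be a generator of $\omega_H$ gives $K_X=-2D_1$.

Let $D_2$ be the prime divisor over $\{w=\ell=0\}$. Then $\operatorname{div}w=3D_1+D_2$, so
$$D:=D_1-D_2\sim4D_1=-2K_X.\tag{7.1}$$

**The transversal singularity.** The zero set of $\mathfrak a$ is the $\lambda$-axis $C$. Let $\eta$ be its generic point, let $o$ be the origin, and put $K=k(\lambda)$. Let $V_0$ be the normalized blowup of $\mathfrak a$ in $\operatorname{Spec}\mathcal O_{X,\eta}$. We compute it by blowing up the origin of the surface $H_K$ and normalizing.

The exceptional curve of that blowup is the integral quartic
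$$Q=\{xyw^2+u^3\ell=0\}\subset\mathbb P^2_K.$$
Differentiating in $\lambda$ shows that $Q$ is regular where $uy\ne0$. So the blowup is regular there too. Two points remain. In the charts below, primes denote division by the chart coordinate.

- At $n=[0:0:1]$, the $w$-chart has equation $x'y'+u'^3\ell'+w=0$. The surface is regular, and $Q=\{w=0\}$ has a node with tangents $x'=0$ and $y'=0$.
- At $[1:1:0]$, the $y$-chart has equation $(x'+yw'^3)w'^2+u'^3\ell'=0$, where $x'$ and $\ell'$ are units. The normalization adjoins $z'=w'/u'$. It has one point $p_1$ here, and is regular there with parameters $y,z'$. The function $u'$ is a unit times $z'^2$.

So $V_0$ is regular and $\mathfrak a\mathcal O_{V_0}=\mathcal O(-E)$. Here $E$ is an integral curve whose only nonregular point is the node $n$, and $E^2=-4$.

The strict transforms of $D_1$ and $D_2$ meet $E$ transversally, at $p_1$ and at $p_2=[\lambda:1:0]$ respectively. On the normalization $\tilde E$ of $E$, the function
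$$\phi=\frac{x-y}{x-\lambda y}$$
has divisor $2p_1-2p_2$. It takes the values $1$ and $\lambda^{-1}$ at the two points over $n$.

**The curve $C$ is obstructed at $o$.** Let $Y$ be a resolution as in §4. Over $\eta$, it is obtained from $V_0$ by blowing up points, including $n$. Its dual graph over $\eta$ therefore contains a cycle consisting of $\tilde E$ and a chain of curves over $n$. Consecutive curves of this cycle meet at $K$-rational points.

The closures of these points in $Y$ map isomorphically onto $C$. So each gives exactly one edge of $\Gamma_C$, at which $\mu_l=1$. Each surface $S_i$ in the cycle has a section over $C$, so it gives exactly one vertex. We obtain a cycle in $\Gamma_C$.

The strict transform of $D$ on $V_0$ has degree zero on $E$, so its pullback is $L_D$ over $\eta$. The line bundle $\mathcal O(2L_D)$ is trivial on each curve of the cycle. On the chain over $n$, use the pullback of the canonical rational section $1$ of $\mathcal O_{V_0}(2D)$. On $\tilde E$, use $\phi^{-1}\cdot1$.

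These trivializations are rational sections $e_i$ of $\mathcal O(2L_D)|_{S_i}$ whose divisors lie in fibres. So in (3.1) we may take $\Psi_\nu$ to be the part of $\frac12\operatorname{div}e_i$ over $o$. The value of the cochain on an edge is then $\frac12\operatorname{ord}_{\lambda=0}(e_j/e_i)$, computed on the corresponding double curve. The sum around the cycle is
$$\pm\tfrac12\big(\operatorname{ord}_{\lambda=0}(1)-\operatorname{ord}_{\lambda=0}(\lambda^{-1})\big)=\pm\tfrac12 .$$
Hence $\rho_C(D)\ne0$, and $C$ is obstructed by (7.1).

**The accumulation points.** Adjunction and the conductor formula give $K_{V_0}=-2E-2D_1$. The Mumford pullback of $-K_X$ is $2D_1+\frac12E$. Their sum is $-\frac32E$, so the number $\alpha_i$ attached to $E$ is $-\frac12$.

Suppose the characteristic is $0$. The pair $(V_0,cE)$ is klt for $0\le c<1$, so Lemma 5.1 gives
$$\mathcal J(X,\mathfrak a^t)_\eta=\{g\in\mathcal O_{X,\eta}:\operatorname{ord}_Eg\ge\lfloor t+\tfrac32\rfloor\}.$$
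Since $\operatorname{ord}_Ey=1$, the jumping numbers at $\eta$ are exactly $\frac12,\frac32,\dots$. Now apply Theorem A.

In characteristic $p$, apply the statement proved in §6 to $\tilde E$. ∎

## 8. Proof of Theorem D

### A family of rational surfaces

Let $B$ be an affine neighbourhood of $0$ in the $\lambda$-line. In $\mathbb P^2\times B$ choose twelve sections, four on each coordinate line $\{x_i=0\}$. Eleven are distinct constant points away from the vertices of the coordinate triangle. The twelfth is $[0:\lambda:1]$. Shrink $B$ so that the sections are disjoint.

Let $W\to B$ be the blowup of these sections. It is a smooth family of rational surfaces. Let $D=D_1+D_2+D_3$ be the strict transform of the triangle. It has simple normal crossings, and $-D$ is the divisor of
$$\theta_W=d\log(x_1/x_3)\wedge d\log(x_2/x_3)\wedge d\lambda .$$
On the generic fibre $W_K$, where $K=k(\lambda)$, the divisor $D$ is a cycle of three $(-3)$-curves. So it is negative definite there, with $D\cdot D_i=-1$.

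For $n\gg0$, the class $\mathcal O_{\mathbb P^2}(n)$ minus the exceptional divisors is ample. It has the same degree on the three curves $D_{i,K}$. Let $H$ be a multiple of it, large enough that:

- $H$ and $H-D$ are very ample;
- $H^i(W_b,jH)=0$ for all $i>0$, $j\ge0$ and $b\in B$;
- $\kappa:=1/(H\cdot D_{i,K})<1$.

Choose the divisor $H$ so that its support does not contain the curve $Z=D_3\cap W_0$. Put $L=D+\kappa H$. On $W_K$, the divisor $L$ is nef and has degree zero on each $D_i$.

Let $v_s$ be the monomial valuation along $Z$ with $v_s(D_3)=1$ and $v_s(\lambda)=s$. Put $\sigma_s=\sigma_{v_s}(L)$. We claim that
$$\sigma_s/s\to\infty\qquad(s\to0).\tag{8.1}$$

The central fibres of $D_1$ and $D_3$ are irreducible. The central fibre of $D_2$ is $Z_1+Z_2$, where $Z_1$ is the exceptional curve over $[0:0:1]$. The curve $Z_1$ meets $D_1$, the curve $Z_2$ meets $D_3$, and $L\cdot Z_1=1+\kappa H\cdot Z_1>0$.

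The divisor $D+W_0$ has simple normal crossings except at $Z_1\cap Z_2$. There, in suitable local coordinates $\lambda,u,u'$, we have $D_2=\{\lambda=uu'\}$ and $Z_1=\{\lambda=u=0\}$. Blowing up $Z_1$ gives simple normal crossings and does not change $D_2$. We are then in the setting of §3, with $S$ the strict transform of $D$ and $M=\operatorname{div}\lambda$.

The graph is a triangle, and all $\mu_l$ equal $1$. For the pullback of $L$ we may take $\Psi=0$ on the first and third surfaces. On the second, (3.1) gives $\psi_{Z_2}-\psi_{Z_1}=L\cdot Z_1\ne0$. So $\rho(L)\ne0$, and Lemma 3.1 proves (8.1).

### The fourfold and its singularities

Put
$$R=\bigoplus_{j\ge0}H^0(W,jH)\,\xi^j,\qquad X=\operatorname{Spec}R,\qquad \mathfrak a=H^0(W,H-D)\,\xi\oplus\bigoplus_{j\ge2}R_j .$$
Let $\pi:Y\to W$ be the total space of $\mathcal O(-H)$, with zero section $E$. The map $Y\to X$ is a resolution of the normal fourfold $X$. It contracts $E$ to the curve $C=V(\mathfrak a)\cong B$ and is an isomorphism elsewhere. Let $\eta$ be the generic point of $C$, and let $o\in C$ be the point $\lambda=0$.

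With $\theta=\theta_W\wedge d\log\xi$, we have $K_Y=-E-\pi^*D$ and $K_X=-\Delta$, where $\Delta$ is the image of $\pi^*D$. So $(X,\Delta)$ is log canonical. Also
$$H^0(X,-mK_X)=\bigoplus_{j\in\mathbb Z}H^0(W,mD+jH)\,\xi^j.\tag{8.2}$$

For $i>0$ we have $H^i(Y,\mathcal O_Y)=\bigoplus_{j\ge0}H^i(W,jH)=0$. So in characteristic $0$ the singularities are rational.

In characteristic $p$, the trace fixes the logarithmic form $\theta/\lambda$. Hence
$$\Phi^e(\lambda^{q-1})=1.\tag{8.3}$$
Since $-K_X\ge0$, this shows that $X$ is $F$-pure.

In the same way each $W_b$ is Frobenius split, because $d\log(x_1/x_3)\wedge d\log(x_2/x_3)$ has no zeros on it. Splitting gives $H^1(W_b,jH)=0$ for $j<0$ as well. So the section ring $R/(\lambda-b)$ of $W_b$ is Cohen–Macaulay and $F$-pure, has an isolated singularity, and has negative $a$-invariant. Such a graded ring is $F$-rational [FW]. Since $F$-rationality lifts from a Cartier divisor [HH, Theorem 4.2], $X$ is $F$-rational.

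We now show that $t_0=(3-\kappa)/2$ is an accumulation point at $o$.

### Step 1: $R_2\subseteq I(t)_\eta$ for all $t<t_0$

Work over $K$. Choose $t'$ with $\max(t,1)<t'<t_0$. For $m\gg0$ put
$$n=\lceil t'm\rceil,\qquad N=(m-1)D+(3m-2n-1)H .$$
Then $N/m$ tends to the ample class $L+(3-2t'-\kappa)H$. By Fujita vanishing, for $m\gg0$ the sum of $N$ and any nef divisor is $0$-regular with respect to both $H$ and $H-D$.

By Mumford's regularity lemma, the multiplication map
$$H^0(N)\otimes H^0(H-D)^{\otimes(m-1)}\otimes H^0(H)^{\otimes2(n-m+1)}\longrightarrow H^0(2mH)$$
on $W_K$ is surjective. So every $g\in R_2$ satisfies
$$g^m\in\mathfrak a^{n}\cdot\mathcal O_X((1-m)K_X)_\eta\qquad(m\gg0).\tag{8.4}$$

Suppose the characteristic is $0$. We have $\mathcal O_X((1-m)K_X)\subseteq\mathcal O_X(-mK_X)$. Log canonicity gives $a_Y(v)+v(K_Y)\ge0$. So (2.1) and (8.4) give $v(g)+a_m(v)\ge t'v(\mathfrak a)$ for all $v$ whose centre contains $\eta$. This exceeds $t\,v(\mathfrak a)$ if $v(\mathfrak a)>0$. If $v(\mathfrak a)=0$, the centre of $v$ meets the smooth locus, so $a_m(v)>0$. Hence $g\in I(t)_\eta$.

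Suppose the characteristic is $p$. The ideal $I(t)$ contains a power of $\mathfrak a$, since $X$ is smooth outside $V(\mathfrak a)$. Take $m=q\gg0$. By (8.3), (8.4) and (2.2), $g=\Phi^e(\lambda^{q-1}g^q)\in I(t)_\eta$.

### Step 2: a bound on log discrepancies

Let $\hat v_s$ be the monomial valuation with weights $1,1,s$ on $E,\pi^*D_3,\pi^*W_0$. Explicitly,
$$\hat v_s\Big(\sum g_j\xi^j\Big)=\min_j\big(v_s(g_j)+j\big).$$
Its centre is $o$. It satisfies $\hat v_s(\mathfrak a)\ge2$ and $a_Y(\hat v_s)+\hat v_s(K_Y)=s$. We claim that
$$a_X(\hat v_s)\le s+1-\kappa-\min(1-\kappa,\ \kappa\sigma_s).\tag{8.5}$$

Let $G\in|mD+jH|$, and put $r=j/m$ and $\gamma=v_s(G)/m$. The corresponding element of (8.2) has $\hat v_s$-value $m(\gamma+r-1)$. By (2.1), it suffices to show that
$$\gamma+r-\kappa\ge\min(1-\kappa,\ \kappa\sigma_s).$$

Intersecting $G$ with $L$ on $W_K$ shows that $r\ge0$. The divisor
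$$G/m-(1-r/\kappa)D\sim_{\mathbb Q}(r/\kappa)L$$
is effective away from $D$, and has degree zero on each $D_{i,K}$. By negative definiteness it is effective. Therefore
$$\gamma\ge(1-r/\kappa)+(r/\kappa)\sigma_s .$$

- If $r\le\kappa$, then $\gamma+r-\kappa\ge(1-r/\kappa)(1-\kappa)+(r/\kappa)\sigma_s\ge\min(1-\kappa,\sigma_s)$.
- If $r\ge\kappa$, then $\gamma+r-\kappa\ge\kappa\gamma+r-\kappa\ge r\sigma_s\ge\kappa\sigma_s$.

This proves (8.5).

### Step 3: conclusion

Suppose $I(t)_o$ is constant on some interval $(t_0-\varepsilon,t_0)$. Choose $g\in R_2$ corresponding to a section that does not vanish identically on $D_3$. By Step 1 there is $h\in R$, with nonzero degree-zero part, such that $hg\in I(t)_o$ for all $t<t_0$.

We have $\hat v_s(hg)\le2+O(s)$. Lemma 2.1 and (8.5) give
$$3-\kappa=2t_0\le\hat v_s(hg)+a_X(\hat v_s)\le3-\kappa+O(s)-\min(1-\kappa,\ \kappa\sigma_s).$$
For small $s$ this contradicts (8.1). So $t_0$ is an accumulation point. ∎
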